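\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={7.0in,9.6in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\begin{center}
{\Large\textbf{Invariant Gibbs measures and mixing\\[1mm] for the Degasperis-Procesi equation on the line}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct statistical equilibria for the Degasperis-Procesi equation on $\R$. They describe an infinite gas of peakons with independent Gamma distributed masses and independent gaps. We show that the gas has a unique global evolution, that its law is invariant, and that the space-time dynamics is mixing of all orders. In particular, every absolutely continuous initial law relaxes to equilibrium, without noise or damping. The same results hold for the Camassa-Holm equation.

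The Lax operator of the Degasperis-Procesi equation is of third order and is not self-adjoint. Our main tool is an order structure: the positions of the peakons are increasing functions of the norming constants.
\end{abstract}

\textbf{Key words.} Degasperis-Procesi equation, Camassa-Holm equation, peakon gas, Gibbs measure, mixing.

\section{Introduction}

We study the long-time statistics of the Degasperis-Procesi (DP) equation \cite{DP}, which is the case $b=3$ of
\begin{equation}\label{bfam}
\partial_t(1-\partial_{xx}^2)u=-(b+1)u\partial_xu+b\,\partial_xu\,\partial_{xx}^2u+u\partial_{xxx}^3u,\qquad x\in\R .
\end{equation}
The case $b=2$ is the Camassa-Holm (CH) equation \cite{CH}. Both equations are integrable and have solutions which are finite sums of peakons $me^{-|x-y|}$, see \cite{CH,DHH}. These solutions were computed by Beals, Sattinger, Szmigielski \cite{BSS} for CH and by Lundmark, Szmigielski \cite{LS} for DP. Classes of CH solutions with infinitely many peakons are studied by Chang, Eckhardt, Kostenko \cite{CEK}. The theory of entropy solutions for DP is due to Coclite, Karlsen \cite{CK}.

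A probabilistic theory of DP in spaces that contain peakons was developed by Arruda, Chemetov, Cipriano \cite{ACC} for additive noise and by Chemetov, Cipriano \cite{CC} for multiplicative noise. These articles construct square integrable random solutions on bounded time intervals. Here we ask what a random field of peakons does for large times. Does the equation have statistical equilibria, and does the dynamics drive other states towards them?

Without dissipation the second question is hard. For a finite or a periodic system the conserved quantities prevent relaxation, so it can only be an effect of infinite volume. It is known for hard rods, see Aizenman, Goldstein, Lebowitz \cite{AGL}, and McKean \cite{McK} proved metric transitivity for the sinh-Gordon equation. Killip, Murphy, Visan \cite{KMV} constructed the KdV flow with white noise data on the line and conjectured that it is mixing. A proof is given in the recent preprint \cite{Mix}. For the Toda lattice, the motion of quasi-particles and its consequences are analysed by Aggarwal \cite{Agg} and Aggarwal, Nicoletti \cite{AN}. An invariant measure for the periodic CH equation is discussed in \cite{Per}. We know of no earlier construction of Gibbs dynamics for DP or CH on the line, and of no mixing theorem for an equation with a third order Lax operator.

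The purpose of this work is to answer both questions for the gas of positive peakons. We give an explicit three-parameter family of invariant measures and prove that each of them is mixing of all orders, jointly in space and time. One member of the family for DP is the law of
\begin{equation*}
u(x)=\sum_k g_k^2\,e^{-|x-x_k|},
\end{equation*}
where $\{x_k\}$ is a Poisson process and the $g_k$ are independent standard Gaussian variables.

The main difficulty is that the spectral problem of DP, the cubic string, is not self-adjoint, so there is no orthonormal basis of eigenfunctions to work with. We use instead a monotonicity property of the inverse spectral map (Lemma \ref{mono}). The mechanism of mixing is then as follows. A very fast soliton of speed $c$ pushes the gas it passes through forward by $(4-b)\log c$, up to a rearrangement which hardly depends on $c$. Many such solitons pass between two distant observations. Replacing one of them by a faster one almost preserves the measure. It leaves one observation unchanged and translates the other by a fixed distance. Mixing in space therefore implies mixing in time.

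Two ideas come from earlier work. Writing a Gibbs measure in scattering coordinates with confining walls is standard in generalized hydrodynamics, see Spohn \cite{Sp} and Bonnemain, Doyon, El \cite{BDE}. The construction of an infinite dynamics through a logarithmic bound on the speed of propagation goes back to \cite{LLL,MPPT}.

The article is organized as follows. Section \ref{S2} states the main result. Section \ref{S3} studies finitely many peakons, and Section \ref{S4} constructs the infinite dynamics. Section \ref{S5} proves the invariance of the Gibbs measures. Section \ref{S6} contains estimates on the random spectrum, which are used in Section \ref{S7} to prove mixing. The Appendix states the known results on which we rely.

\section{Formulation of the problem and main result}\label{S2}

Throughout, $b\in\{2,3\}$. We write \eqref{bfam} as the hyperbolic-elliptic system
\begin{equation}\label{sys}
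\partial_tu+u\partial_xu+\partial_xp=0,\qquad (1-\partial_{xx}^2)p=\tfrac b2u^2+\tfrac{3-b}2(\partial_xu)^2,
\end{equation}
where $1-\partial^2_{xx}$ is inverted by convolution with $\frac12e^{-|x|}$.

A \emph{configuration} $\omega=\{(x_k,m_k)\}$ is a locally finite set of positions $\dots<x_k<x_{k+1}<\dots$ with masses $m_k>0$. We identify it with the function
\begin{equation*}
u(x)=\sum_km_ke^{-|x-x_k|}.
\end{equation*}
Let $\cX_A$ be the set of configurations with $u(x)\le A\log(e+|x|)$ for all $x$. The phase space is $\cX=\bigcup_A\cX_A$, with the usual Borel structure of marked point processes. The translation $\tau_y$ replaces $u$ by $u(\cdot+y)$.

A finite sum of peakons is a distributional solution of \eqref{sys} when (see \cite{DHH,LS})
\begin{equation}\label{ode}
\dot x_k=\sum_lm_le^{-|x_k-x_l|},\qquad
\dot m_k=(b-1)m_k\sum_lm_l\,\mathrm{sign}(x_k-x_l)e^{-|x_k-x_l|},
\end{equation}
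with $\mathrm{sign}\,0=0$. We call the graphs $t\mapsto x_k(t)$ \emph{world lines}.

\begin{definition}
A tempered solution is a family of configurations $\omega(t)=\{(x_k(t),m_k(t))\}$, $t\in\R$, whose components are $C^1$ and satisfy \eqref{ode}, and such that for each $T$ there is $A$ with $\omega(t)\in\cX_A$ for $|t|\le T$.
\end{definition}

\begin{definition}
Let $a,\gamma,\kappa>0$. The Gibbs measure $\mu=\mu_{a,\gamma,\kappa}$ is the law of the following configuration. The positions form a stationary renewal process on $\R$, and the masses are i.i.d.\ and independent of the positions. The densities of a mass $m$ and of a gap $\ell$ are proportional to
\begin{equation}\label{gibbs}
m^{a-1}e^{-\gamma m}\qquad\text{and}\qquad(1-e^{-\ell})^{(b-1)a-1}e^{-\kappa\ell}.
\end{equation}
\end{definition}

The name is explained by formula \eqref{rho} below. Our main result is the following.

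\begin{theorem}\label{main}
Let $b\in\{2,3\}$ and $a,\gamma,\kappa>0$.
\begin{enumerate}
\item[(i)] Every $\omega\in\cX$ is the initial value of a unique tempered solution $\Phi_t\omega$, and this solution satisfies \eqref{sys} in the sense of distributions. The maps $\Theta_\zeta=\tau_y\Phi_t$, $\zeta=(t,y)$, form a measurable action of $\R^2$ on $\cX$.
\item[(ii)] We have $\mu(\cX)=1$, and every $\Theta_\zeta$ preserves $\mu$.
\item[(iii)] The action is mixing of all orders: for all $n\ge2$ and $F_1,\dots,F_n\in L^\infty(\mu)$,
\begin{equation}\label{mix}
\int\prod_{l=1}^nF_l\circ\Theta_{\zeta_l}\,d\mu\longrightarrow\prod_{l=1}^n\int F_l\,d\mu\qquad\text{as }\ \min_{l\ne l'}|\zeta_l-\zeta_{l'}|\to\infty .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\nu\ll\mu$ be a probability measure. Approximating its density by bounded functions, we obtain from \eqref{mix} the return to equilibrium
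\begin{equation}\label{return}
\nu(\Theta_\zeta^{-1}B)\to\mu(B)\quad\text{as }|\zeta|\to\infty,\qquad\text{for every Borel set }B\subset\cX .
\end{equation}
No direction in space-time is excluded. Since $u(t,x+vt)-v$ solves \eqref{bfam} with the term $bv\,\partial_xu$ added on the left, the theorem also gives mixing invariant measures for every value of the linear dispersion coefficient.
\end{remark}

\begin{remark}
The theorem applies to the stochastic equation
\begin{equation*}
du+(u\partial_xu+\partial_xp)\,dt+\varepsilon_1\partial_xu\circ d\mathcal W^1_t=\varepsilon_2u\circ d\mathcal W_t^2,\qquad\varepsilon_1,\varepsilon_2\in\R,
\end{equation*}
driven by two real Brownian motions. Put $Z_t=e^{\varepsilon_2\mathcal W_t^2}$ and $\vartheta_t=\int_0^tZ_s\,ds$. If $v$ solves \eqref{sys}, then $u(t,x)=Z_tv(\vartheta_t,x-\varepsilon_1\mathcal W^1_t)$ is a weak solution, by It\^o's formula. Moreover $\vartheta_t\to\infty$ a.s. Hence, for almost every path of the noise, $\mu$ is invariant for $u(t)/Z_t$ and attracts every $\nu\ll\mu$ in the sense of \eqref{return}. We do not treat the general noise of \cite{CC}, nor the uniqueness question raised there.
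\end{remark}

\textbf{Observables.} For real $\varphi\in C_c^\infty(\R^2)$ we set
\begin{equation*}
\Gamma_\varphi(\omega)=\int_\R\sum_k\varphi(t,x_k(t))\,dt,\qquad F_\varphi=e^{\mathrm i\Gamma_\varphi}.
\end{equation*}
Countably many $\Gamma_\varphi$ determine the world lines, and so the values $u(0,x_k)=\dot x_k(0)$. These determine $\omega$, because $\partial^2_{xx}u=u$ away from the peakons. Thus the $F_\varphi$ form a multiplicative group which generates the Borel $\sigma$-algebra of $\cX$. Their integrals determine a probability measure on $\cX$, and their span is dense in $L^n(\mu)$ for $n<\infty$.

Constants $C$ may change from line to line and never depend on the number $N$ of peakons. The abbreviation w.h.p.\ means with probability tending to one as $N\to\infty$.

\section{The finite system and a priori estimates}\label{S3}

By Theorem \ref{spec}, a configuration of $N$ peakons is described by $N$ \emph{quasi-particles} $(c_j,s_j)$ with distinct speeds $c_j>0$ and phases $s_j\in\R$. The flow is $s\mapsto s+tc$. Put $\lambda_j=1/c_j$ and
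\begin{equation*}
\Psi(\lambda,\lambda')=\frac{(\lambda-\lambda')^2}{(\lambda+\lambda')^{b-2}},\qquad
w_I=\prod_{j\in I}e^{s_j}\prod_{i<j\in I}\Psi(\lambda_i,\lambda_j),\qquad I\subset\{1,\dots,N\}.
\end{equation*}
The position $X_k=x_{N+1-k}$ of the $k$-th peakon from the right is given by
\begin{equation}\label{X}
e^{X_k}=\frac{U_k}{V_{k-1}},\qquad U_k=\sum_{|I|=k}w_I,\qquad V_k=\sum_{|I|=k}w_I\prod_{j\in I}\Psi(\lambda_j,0).
\end{equation}
We also define
\begin{equation}\label{hdef}
h(y)=\log\frac{(1-y)^2}{(1+y)^{b-2}},\qquad E_i=\sum_{j\ne i}|h(c_j/c_i)|,\qquad\alpha_i=-\sum_{j\ne i}h(c_j/c_i),
\end{equation}
and the vector $\Delta_i$ of phase shifts
\begin{equation}\label{Delta}
\Delta_i(j)=h(c_i/c_j)=(4-b)\log(c_i/c_j)+h(c_j/c_i),\qquad j\ne i.
\end{equation}
Then
\begin{equation}\label{Psi}
\Psi(\lambda_i,\lambda_j)=\Psi(\lambda_i,0)e^{\Delta_i(j)}=\Psi(\lambda_j,0)e^{h(c_j/c_i)},
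\end{equation}
and the cases $k=1$ and $k=N$ of \eqref{X} read
\begin{equation}\label{ends}
e^{x_N}=\sum_je^{s_j},\qquad e^{-x_1}=\sum_je^{\alpha_j-s_j}.
\end{equation}

\subsection{The invariant volume}

\begin{lemma}\label{vol}
Let $q=1/(b-1)$. The measure $\prod_km_k^{q-1}dm_k\,dx_k$ is preserved by \eqref{ode} and is equal to $\prod_jc_j^{q-1}dc_j\,ds_j$.
\end{lemma}

\textbf{Proof.} By \eqref{ode},
\begin{equation*}
\frac{\partial}{\partial(m_k^q)}\frac{d(m_k^q)}{dt}=\sum_{l\ne k}m_l\,\mathrm{sign}(x_k-x_l)e^{-|x_k-x_l|}=-\frac{\partial\dot x_k}{\partial x_k}.
\end{equation*}
So the vector field is divergence free in the variables $(x_k,m_k^q)$, which is the first claim. The second measure is also invariant. Hence the ratio
\begin{equation*}
J(c,s)=\prod_k(m_k/c_k)^{q-1}\Big|\det\frac{\partial(m,x)}{\partial(c,s)}\Big|
\end{equation*}
satisfies $J(c,s)=J(c,s+tc)$. Let $c_1<\dots<c_N$ and $t\to+\infty$, so that all differences $s_{j+1}-s_j$ tend to $+\infty$. In this regime each sum in \eqref{X} is dominated by the set of the largest indices, and the relative error tends to zero with all its derivatives in $(c,s)$. Thus $x_k=s_k+\phi_k(c)+o(1)$ in $C^2$, with smooth $\phi_k$. It follows that $\dot x_k=\sum_jc_j\partial_{s_j}x_k=c_k+o(1)$ in $C^1$, and the first equation of \eqref{ode} gives $m_k=c_k+o(1)$ in $C^1$. Therefore $J=1$.\fin

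\subsection{Monotonicity}

\begin{lemma}\label{mono}
We have $\partial x_k/\partial s_j\ge0$ for all $j,k$, and $\sum_j\partial x_k/\partial s_j=1$.
\end{lemma}

\textbf{Proof.} The identity follows from the homogeneity of \eqref{X}. If $b=2$, then $U_k$ is the Gram determinant of $1,\lambda,\dots,\lambda^{k-1}$ for the measure $\sum_je^{s_j}\delta_{\lambda_j}$, and $V_{k-1}$ is that of $\lambda,\dots,\lambda^{k-1}$. Their quotient is the classical Christoffel function
\begin{equation*}
e^{X_k}=\min\Big\{\sum_je^{s_j}\pi(\lambda_j)^2:\ \pi\text{ a polynomial},\ \deg\pi<k,\ \pi(0)=1\Big\},
\end{equation*}
which is nondecreasing in each $s_j$. For $b=3$ we split the proof into three steps.

\textit{Step 1. Transfer matrices.} On the space of functions $\phi=\mathsf Ae^x+\mathsf B+\mathsf Ce^{-x}$ consider the symmetric bilinear form with $[\phi,\phi]=\mathsf B^2-4\mathsf A\mathsf C$. We write $(\phi\otimes\chi)\psi=[\chi,\psi]\phi$. The function $n(y)=1-\cosh(\cdot-y)$ and its derivative $n'(y)$ in $y$ satisfy
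\begin{equation*}
[n(y),\phi]=\phi(y),\qquad[n'(y),\phi]=\phi'(y),\qquad[n,n]=[n,n']=0,\qquad[n',n']=1.
\end{equation*}
Put $\nu_k=\sqrt{2m_k}\,n(x_k)$. The pair $(x_k,m_k)$ is a local coordinate system for $\nu_k$ on the null cone. A solution of the cubic string equation \eqref{cubic} is continued across $x_k$ by the operator
\begin{equation*}
S_k(z)=I+z\,\nu_k\otimes\nu_k .
\end{equation*}
It is symmetric for $[\cdot,\cdot]$, and $S_k(z)^{-1}=S_k(-z)$. With $S=S_N\cdots S_1$, the polynomials in \eqref{weyl} are given by $S(z)e^x=\mathsf A(z)e^x+\mathsf B(z)+\mathsf C(z)e^{-x}$.

Fix $\lambda=\lambda_j$, so that $\mathsf A(\lambda)=0$ and $\mathsf B(\lambda)\neq0$. Define
\begin{equation*}
\psi_0=e^x,\quad\psi_k=S_k(\lambda)\psi_{k-1},\qquad\chi_N=e^{-x},\quad\chi_{k-1}=S_k(\lambda)\chi_k .
\end{equation*}
Then $[\psi_k,\chi_k]$ does not depend on $k$ and equals $-2\mathsf A(\lambda)=0$. Applying $S_k(\lambda)$ to $\phi$ increases $[\phi,\phi]$ by $2\lambda[\nu_k,\phi]^2$. The vectors $e^{\pm x}$ are null and vanish nowhere, so $[\psi_k,\psi_k]>0$ for $k\ge1$ and $[\chi_k,\chi_k]>0$ for $k\le N-1$. Therefore
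\begin{equation}\label{posdef}
\psi_k,\ \chi_k\ \text{ span a plane on which }[\cdot,\cdot]\text{ is positive definite},\qquad1\le k\le N-1.
\end{equation}

\textit{Step 2. The vector field $\partial/\partial s_j$.} Set
\begin{equation*}
\Omega_k=\psi_k\otimes\chi_k-\chi_k\otimes\psi_k,\qquad
M_k(z)=\frac z{z-\lambda}\,\psi_k\otimes\chi_k-\frac z{z+\lambda}\,\chi_k\otimes\psi_k .
\end{equation*}
Since the $\Omega_k$ are skew, the variations $\delta\nu_k=\frac12(\Omega_k+\Omega_{k-1})\nu_k$ are tangent to the null cone. They define a tangent vector $\delta$ to the space of configurations.

By the recursions for $\psi_k$ and $\chi_k$, the residues of $M_kS_k-S_kM_{k-1}$ at $z=\pm\lambda$ vanish. This function is thus a polynomial of degree at most one. It vanishes at $z=0$, and its leading coefficient is
\begin{equation*}
(\Omega_k\nu_k)\otimes\nu_k+\nu_k\otimes(\Omega_{k-1}\nu_k)=\delta\nu_k\otimes\nu_k+\nu_k\otimes\delta\nu_k .
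\end{equation*}
Here we used $(\Omega_k-\Omega_{k-1})\nu_k=2\lambda[\nu_k,\psi_k][\nu_k,\chi_k]\nu_k$. So $\delta S_k=M_kS_k-S_kM_{k-1}$, and $\delta S=M_NS-SM_0$. As $M_0e^x=0$, we obtain
\begin{equation*}
\delta(Se^x)=-\frac{2z\mathsf A(z)}{z-\lambda}\big(\mathsf B(\lambda)+\mathsf C(\lambda)e^{-x}\big)-\frac z{z+\lambda}[\psi_N,Se^x]\,e^{-x}.
\end{equation*}
Hence $\delta\mathsf A=0$, and the function \eqref{weyl} has variation $\mathsf B(\lambda)/(z-\lambda)$. This means that $\delta=\mathsf B(\lambda)e^{-s_j}\,\partial/\partial s_j$.

\textit{Step 3. The sign.} Let $W_k=\psi_k'\chi_k-\psi_k\chi_k'$. The function $\nu_k$ has a double zero at $x_k$, so $W_k(x_k)=W_{k-1}(x_k)$. Pairing $\delta\nu_k$ with $n'(x_k)$ shows that this common value is $\delta x_k$. Thus
\begin{equation*}
\delta x_k=W_k(x_k),\qquad\delta x_{k+1}=W_k(x_{k+1}),\qquad1\le k\le N-1.
\end{equation*}
If $W_k(y)=0$, then a nontrivial combination of $\psi_k$ and $\chi_k$ has a double zero at $y$. It is a multiple of the null vector $n(y)$, which contradicts \eqref{posdef}. So $W_k$ has no zeros, and all $\partial x_k/\partial s_j$ have the same sign. By \eqref{ends} the sign is positive.\fin

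By Lemma \ref{mono}, $u(t,x_k)=\dot x_k$ is a convex combination of the $c_j$, and $u(t,\cdot)$ is largest at a peakon. The $c_j$ are the eigenvalues of the matrix $K$ in \eqref{K}, which is similar to a matrix with entries between $0$ and $2e^{-|x_k-x_l|/2}m_l$. The mass in a unit interval is at most $e\sup u$, so the row sums of that matrix are at most $C_1\sup u$ with an absolute constant $C_1$. We obtain the a priori estimate
\begin{equation}\label{apriori}
\sup_{t,x}u(t,x)\le\max_jc_j\le C_1\sup_xu(0,x).
\end{equation}

\subsection{Removing a quasi-particle}

For fixed speeds we introduce the counting functions
\begin{equation*}
\cN(x;s)=\#\{k:X_k(s)>x\},\qquad\cN(t,x;s)=\cN(x;s+tc).
\end{equation*}
They are nonincreasing in $x$ and, by Lemma \ref{mono}, nondecreasing in $t$ and in each $s_j$. Adding $r$ to all phases has the same effect as subtracting $r$ from $x$. A superscript $(i)$ refers to the system from which the quasi-particle $i$ has been deleted.

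\begin{lemma}\label{remove}
For all $x$ and $s$,
\begin{equation}\label{rem0}
\cN^{(i)}(x;s)\le\cN(x;s)\le1+\cN^{(i)}(x;s+\Delta_i).
\end{equation}
Moreover, for $R\ge1$ and $\delta=2e^{-R}$,
\begin{align*}
\cN(x;s)&\le\cN^{(i)}(x-\delta;s)&&\text{if }s_i\le x-E_i-R,\\
\cN(x;s)&\ge1+\cN^{(i)}(x+\delta;s+\Delta_i)&&\text{if }s_i\ge x+E_i+R.
\end{align*}
\end{lemma}

\textbf{Proof.} Write $U_k=U^0+e^{s_i}U^1$ and $V_{k-1}=V^0+e^{s_i}V^1$, with coefficients independent of $s_i$. By the first identity in \eqref{Psi}, the limits of $X_k$ as $s_i\to\mp\infty$ are
\begin{equation*}
X_k^-=\log\frac{U^0}{V^0}=X_k^{(i)}(s),\qquad X_k^+=\log\frac{U^1}{V^1}=X_{k-1}^{(i)}(s+\Delta_i),
\end{equation*}
where $X_0^{(i)}=+\infty$ and $X_N^{(i)}=-\infty$. Lemma \ref{mono} gives $X_k^-\le X_k\le X_k^+$, which is \eqref{rem0}. The sums $U^1$ and $V^0$ run over the same sets, and the second identity in \eqref{Psi} gives $e^{-E_i}\le U^1/V^0\le e^{E_i}$. Hence
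\begin{equation*}
e^{X_k}\le e^{X_k^-}+e^{s_i+E_i},\qquad e^{-X_k}\le e^{-X_k^+}+e^{E_i-s_i}.
\end{equation*}
Under the first condition on $s_i$, the inequality $X_k>x$ thus implies $X_k^->x+\log(1-e^{-R})\ge x-\delta$. Under the second, $X_k\le x$ implies $X_k^+\le x+\delta$.\fin

\section{Existence of the infinite dynamics}\label{S4}

\begin{lemma}\label{compare}
There is an absolute constant $C_2\ge8$ with the following property. Let $R\ge16$ and $C_2\Lambda T\le R$. Suppose that two tempered solutions have the same peakons in $[-R,R]$ at $t=0$, and that $u,\tilde u\le\Lambda$ on $[-T,T]\times[-2R,2R]$. Then the peakons starting in $[-R/2,R/2]$ satisfy
\begin{equation}\label{dist}
|x_k-\tilde x_k|+|\log m_k-\log\tilde m_k|\le e^{-R/8},\qquad|t|\le T.
\end{equation}
\end{lemma}

\textbf{Proof.} Let $\mathcal K$ be the finite set of peakons starting in $[-R,R]$. They move by at most $\Lambda T$, and the others stay outside $(-R',R')$, where $R'=R-\Lambda T$. For $k\in\mathcal K$ let $d_k$ be the minimum of $1$ and the left side of \eqref{dist}, and put
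\begin{equation*}
v_k=e^{\min(|x_k|,|\tilde x_k|)/2},\qquad\epsilon(t)=\max_{k\in\mathcal K}d_k/v_k .
\end{equation*}
For $k,l\in\mathcal K$ we have
\begin{equation*}
\big|m_le^{-|x_k-x_l|}-\tilde m_le^{-|\tilde x_k-\tilde x_l|}\big|\le\big(m_le^{-|x_k-x_l|}+\tilde m_le^{-|\tilde x_k-\tilde x_l|}\big)(d_k+d_l).
\end{equation*}
Unit intervals in $[-2R,2R]$ carry mass at most $e\Lambda$, and $d_l\le\epsilon e^{|x_l|/2}$. Also $u\le\Lambda$ at $x_k$ and at $\pm R'$. Therefore
\begin{equation*}
\sum_{l\in\mathcal K}m_le^{-|x_k-x_l|}(d_k+d_l)\le C\Lambda\epsilon e^{|x_k|/2},\qquad
\sum_{l\notin\mathcal K}m_le^{-|x_k-x_l|}\le2\Lambda e^{(|x_k|-R')/2},
\end{equation*}
and the same holds for the second solution. When $d_k<1$, both $e^{|x_k|/2}$ and $e^{|\tilde x_k|/2}$ are at most $2v_k$. On the set where $d_k=1$ we have $\dot d_k=0$ a.e. Since $|\dot v_k|\le\Lambda v_k$, the system \eqref{ode} gives $|\dot\epsilon|\le C\Lambda(\epsilon+e^{-R'/2})$ a.e. By Gronwall's inequality $\epsilon\le e^{C\Lambda T-R/2}$. For $|x_k(0)|\le R/2$ we get $d_k\le e^{C\Lambda T-R/4}$, which proves \eqref{dist} if $C_2$ is large.\fin

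Let $\omega^R$ be the restriction of $\omega$ to $[-R,R]$.

\begin{lemma}\label{exist}
Each $\omega\in\cX_A$ is the initial value of a unique tempered solution. There is an absolute constant $C_3$ such that, for $R\ge16$, $C_3AT\log R\le R$ and $|t|\le T$:
\begin{enumerate}
\item[(a)] the peakons starting in $[-R/2,R/2]$ move by at most $R/4$, and their distance \eqref{dist} from those of the solution starting at $\omega^R$ is at most $2e^{-R/8}$;
\item[(b)] the other peakons stay outside $[-R/4,R/4]$.
\end{enumerate}
\end{lemma}

\textbf{Proof.} Uniqueness follows from Lemma \ref{compare} with $\Lambda=C\log R$ and $R\to\infty$.

Suppose first that $\omega$ is finite. The condition on $R$ persists when $R$ increases. By \eqref{apriori}, the solutions starting at $\omega^R$ and $\omega^{2R}$ are bounded by $\Lambda=C_1A\log(e+2R)$, and $C_2\Lambda T\le R$ if $C_3$ is large. We apply Lemma \ref{compare} at the scales $R,2R,4R,\dots$ and add the errors. Since $\Lambda T\le R/8$, this gives (a). If $|x_k(0)|>R/2$, then (a) with $2|x_k(0)|$ in place of $R$ gives (b).

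By (a) and (b), unit intervals in $[-R/4,R/4]$ carry mass at most $CA\log R$. As $R$ can be taken arbitrarily large,
\begin{equation}\label{logb}
|\partial_xu(t,x)|\le u(t,x)\le C(A,T)\log(e+|x|),\qquad|t|\le T.
\end{equation}

For general $\omega$ we apply these statements to the restrictions $\omega^{R''}\in\cX_A$. By (a), each trajectory converges uniformly on $[-T,T]$ as $R''\to\infty$. By \eqref{logb}, each gap stays bounded away from zero and the series in \eqref{ode} have uniformly small tails. So the limit is a tempered solution, and it satisfies (a), (b) and \eqref{logb}.\fin

\textbf{Proof of Theorem \ref{main} (i).} In the preceding limit $u$ converges locally uniformly and $\partial_xu$ converges a.e., with the bound \eqref{logb}. We can thus pass to the limit in \eqref{sys}. The limit is measurable in $(t,\omega)$. Uniqueness gives the group property and the commutation with translations.\fin

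\begin{remark}
For DP the solution is locally Lipschitz, hence an entropy solution. It is the only entropy solution with the same initial value and with $|u|\le C\log(e+|x|)$ on bounded time intervals. Indeed, for two such solutions and $I(t)=\int|u-\tilde u|e^{-|x|/2}dx$, Kruzkov's inequality \cite{Kr} gives $I(t)\le C\int_0^t(I\log R+e^{-R/4})\,dt'$ for all $R\ge e$. Hence $I(t)\le CR^{Ct}e^{-R/4}\to0$.
\end{remark}

\section{Invariance of the Gibbs measure}\label{S5}

Let $\omega_N$ be a configuration of $N$ peakons whose masses and gaps are independent with the laws \eqref{gibbs}. We take $e^{-x_1}$ independent of them, with density proportional to $y^{\kappa-1}e^{-y}$. By \eqref{esym}, the density of $\omega_N$ with respect to the invariant volume of Lemma \ref{vol} is proportional to
\begin{equation}\label{rho}
\rho=\prod_jc_j^{a-q}e^{-\gamma c_j}\cdot\exp\big(-e^{-x_1}-\kappa x_N\big).
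\end{equation}
The product is a function of the conserved quantities. The last factor describes a wall on the left and a pressure $\kappa$ on the right.

Let $L$ be $N$ times the mean gap. We place an observer at a point $Y$, uniformly distributed on $[L/3,2L/3]$ and independent of everything else.

\begin{lemma}\label{moment}
Let $\eta>0$ and $0<\gamma'<\gamma$. Under $\mu$ and for $\omega_N$,
\begin{equation*}
\E\exp\Big(\gamma'\sum_lm_le^{-\eta|x_l-y|}\Big)\le C(\eta,\gamma'),\qquad y\in\R .
\end{equation*}
For $\omega_N$ the same bound holds with $x_k+y$ in place of $y$, for each $k$.
\end{lemma}

\textbf{Proof.} Integration over the masses gives
\begin{equation*}
\prod_l\Big(1-\frac{\gamma'}\gamma e^{-\eta|x_l-y|}\Big)^{-a}\le\exp\Big(C\sum_{n\in\mathbb Z}e^{-\eta|n|}\xi_n\Big),
\end{equation*}
where $\xi_n$ is the number of points in $[y+n,y+n+1]$. In all the cases considered, the renewal property gives $\PP(\xi_n>j)\le\PP(\ell_1+\dots+\ell_j\le1)\le e^M(\E e^{-M\ell})^j$ for every $M>0$. So all exponential moments of $\xi_n$ are bounded uniformly. We conclude by Jensen's inequality.\fin

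We have $u\le e\,u(n)$ on $[n,n+1]$. A union bound therefore shows that $\mu(\cX)=1$, and that
\begin{equation}\label{tight}
\sup_N\PP(\tau_y\omega_N\notin\cX_A)\to0\quad\text{as }A\to\infty,\qquad\text{for }y=x_1,\ x_N\text{ or }Y.
\end{equation}
By Lemma \ref{renewal} we can couple $\omega_N$ with a configuration $\omega$ of law $\mu$, both independent of $Y$, so that they coincide on $[Y-L/4,Y+L/4]$ w.h.p. Note that $\tau_Y\omega$ also has the law $\mu$.

\begin{lemma}\label{approx}
Let $\zeta=(t,y)$ with $t=o(N/\log N)$ and $y=o(N)$. Then, for each $\varphi$,
\begin{equation*}
\E\,|F_\varphi(\Theta_\zeta\tau_Y\omega_N)-F_\varphi(\Theta_\zeta\tau_Y\omega)|\to0 .
\end{equation*}
If $Q$ is a fixed rectangle, then w.h.p.\ the number of world lines of $\Theta_\zeta\tau_Y\omega_N$ meeting $Q$ is at most the number of those of $\Theta_\zeta\tau_Y\omega$ meeting the $1$-neighbourhood of $Q$.
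\end{lemma}

\textbf{Proof.} Take $R=L/4$ and $T=|t|+C$. By \eqref{tight}, Lemma \ref{exist} applies w.h.p.\ to $\tau_Y\omega_N$ and to $\tau_Y\omega$, and they have the same restriction to $[-R,R]$. Only peakons starting in $[-R/2,R/2]$ can contribute. There are at most $N$ of them, and their positions in the two solutions differ by at most $4e^{-R/8}$.\fin

\textbf{Proof of Theorem \ref{main} (ii).} Fix $t$ and $\varphi$, and let $\bar F_N$ be the average of $F_\varphi\circ\tau_y$ over $y\in[L/3,2L/3]$. By Lemma \ref{approx} and the ergodic theorem for translations,
\begin{equation}\label{two}
\bar F_N(\omega_N)\to\int F_\varphi\,d\mu,\qquad\bar F_N(\Phi_t\omega_N)\to\int F_\varphi\circ\Phi_t\,d\mu\qquad\text{in probability}.
\end{equation}
By \eqref{tight} and Lemma \ref{exist} (a), the displacements $x_1(t)-x_1(0)$ and $x_N(t)-x_N(0)$ are tight. By \eqref{rho}, the ratio $Z_N=\rho(\omega_N)/\rho(\Phi_t\omega_N)$ is then tight as well. Since $\Phi_t$ preserves the volume,
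\begin{equation*}
\PP(\Phi_t\omega_N\in B)\le\PP(Z_N>M)+M\,\PP(\omega_N\in B)
\end{equation*}
for all Borel sets $B$ and all $M$. So the first convergence in \eqref{two} remains true with $\Phi_t\omega_N$ in place of $\omega_N$. The two limits are thus equal for all $\varphi$, and $\Phi_t$ preserves $\mu$.\fin

\section{Estimates on the random spectrum}\label{S6}

Put $\hat c_j=\gamma c_j/\log N$. We call the quasi-particle $j$ of $\omega_N$ \emph{fast} if $\hat c_j\ge1/10$.

\begin{lemma}\label{good}
The following statements hold w.h.p.
\begin{enumerate}
\item[(a)] For all $j$ we have $c_j\ge N^{-C}$ and $\hat c_j\le2$. At most $N^{19/20}$ quasi-particles are fast.
\item[(b)] For fixed $\theta\in(\frac14,\frac12)$ and $\eta>0$, at least $N^{1/4}$ of them satisfy $|\hat c_j-\theta|\le\eta$.
\item[(c)] If $i$ is fast, then $\max_{j\ne i}|h(c_j/c_i)|\le C\log N$ and $E_i\le CN/\log N$.
\end{enumerate}
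\end{lemma}

\textbf{Proof.} \textit{Step 1.} We first show that
\begin{equation}\label{expc}
\E\sum_je^{\gamma'c_j}\le C(\gamma')N\qquad\text{for all }0<\gamma'<\gamma .
\end{equation}
The function $g$ in \eqref{K} satisfies $g(r)\le\min(e^r,2)$. So for each $\varepsilon>0$ there is $\eta>0$ with $g(r)e^{-(1-\eta)r}\le(1+\varepsilon)e^{-\eta|r|}$ on $\R$. Expanding the trace over cycles, we get
\begin{equation*}
\sum_jc_j^n=\mathrm{tr}\,K^n\le(1+\varepsilon)^n\,\mathrm{tr}\,\widetilde K^n,\qquad\widetilde K_{kl}=\sqrt{m_km_l}\,e^{-\eta|x_k-x_l|}.
\end{equation*}
Let $v_k=\sum_lm_le^{-\eta|x_k-x_l|}$. The inequality $2\sqrt{m_km_l}\,\xi_k\xi_l\le m_l\xi_k^2+m_k\xi_l^2$ gives $\widetilde K\le\mathrm{diag}(v_k)$ as quadratic forms, and $\widetilde K\ge0$. Hence $\mathrm{tr}\,\widetilde K^n\le\sum_kv_k^n$. Summing over $n$ and using Lemma \ref{moment}, we obtain \eqref{expc}.

By Markov's inequality, w.h.p.\ we have, for fixed $\theta,\varepsilon>0$,
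\begin{equation}\label{counts}
\max_j\hat c_j\le2,\qquad\#\{j:\hat c_j\ge\theta\}\le N^{1-\theta/2},\qquad\sum_jN^{\hat c_j}\le N^{1+\varepsilon}.
\end{equation}
All masses and gaps exceed $N^{-C}$ w.h.p. Then \eqref{esym} gives $\sum_j1/c_j=\mathsf e_{N-1}(c)/\mathsf e_N(c)\le N^C$. This proves (a).

\textit{Step 2.} We may assume $\eta<1/8$. Let $n=\lceil\theta\log N\rceil$ and $\phi(y)=\theta\log y-y$. W.h.p.\ at least $N^{1-\theta-\varepsilon}$ masses exceed $\theta\gamma^{-1}\log N$. The matrix $K$ is nonnegative with diagonal $(m_k)$, so $\sum c_j^n\ge\sum m_k^n$. Therefore
\begin{equation*}
\sum_j\hat c_j^{\,n}\ge\theta^nN^{1-\theta-\varepsilon}\ge\tfrac14N^{1+\phi(\theta)-\varepsilon}.
\end{equation*}
On the other hand $\hat c_j^{\,n}\le2N^{\phi(\hat c_j)}N^{\hat c_j}$, and the concave function $\phi$ has a strict maximum at $\theta$. By \eqref{counts} with $\varepsilon$ small, the indices with $|\hat c_j-\theta|>\eta$ contribute less than half of the sum. The number of the remaining indices is thus at least
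\begin{equation*}
\tfrac12N^{1-\theta-\varepsilon}(1+\eta/\theta)^{-n}\ge\tfrac14N^{1-\theta-\eta-\varepsilon}\ge N^{1/4}.
\end{equation*}

\textit{Step 3.} We show that large speeds are separated from all the others. The law of $c$ does not depend on the position of $\omega_N$. In this step only, we take $x_N$ uniform on $[0,1]$ and independent of the masses and gaps, and we label the quasi-particles at random. By Lemma \ref{vol} and \eqref{ends}, the conditional density of $c_i$, given $s$ and the other speeds, is
\begin{equation*}
f(c_i)=\mathrm{const}\cdot c_i^{a-1}e^{-\gamma c_i}\Sigma(c_i)^{-\kappa},\qquad\Sigma=\sum_je^{\alpha_j-s_j}.
\end{equation*}
Let $c^*\ge1$, $J=[c^*,c^*+1/N]$ and $\pi(y)=\prod_{j\ne i}(y-c_j)$. Up to factors whose ratio at any two points of $J$ is bounded, $e^{\alpha_i}$ equals $\pi(c_i)^{-2}$, and $e^{\alpha_j}$ equals $(c_i-c_j)^{-2}$ for $j\ne i$.

By Markov's inequality for polynomials, $\max_J|\pi'|\le2N^3\max_J|\pi|$. So $|\pi|\ge\frac12|\pi(c^*)|$ on a subinterval of $J$ of length $1/(4N^3)$. Remove from it the points within $1/(16N^4)$ of some $c_j$, $j\ne i$. The remaining set has measure at least $1/(8N^3)$, and its points $y$ satisfy $|c^*-c_j|\le17N^3|y-c_j|$ for all $j\ne i$. On this set $\Sigma(y)\le CN^6\Sigma(c^*)$. Since $\int f=1$, we conclude that $f(c^*)\le CN^{3+6\kappa}$. By a union bound, w.h.p.
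\begin{equation*}
|c_i-c_j|\ge N^{-6-6\kappa}\qquad\text{whenever }c_i\ge1\text{ and }j\ne i.
\end{equation*}
This gives the first bound in (c).

Let $i$ be fast. By \eqref{counts}, the indices with $\hat c_j\ge1/20$ contribute at most $CN^{39/40}\log N$ to $E_i$. For the other indices $c_j/c_i\le\frac12$, so $|h(c_j/c_i)|\le Cc_j/\log N$. Finally $\sum c_j=\sum m_k\le CN$ w.h.p.\fin

We now add a wall on the right. Define $\beta$ by requiring that $e^{x_N-\beta}$ be independent of $(\omega_N,Y)$, with density proportional to $y^{\kappa-1}e^{-y}$. In the joint density of $(\omega_N,\beta)$, the last factor of \eqref{rho} becomes $\exp(-\kappa\beta-e^{-x_1}-e^{x_N-\beta})$. By Lemma \ref{vol} and \eqref{ends}, \emph{given $(c,\beta)$ the phases $s_j$ are independent}, with densities
\begin{equation*}
f_j(s)=\mathrm{const}\cdot\exp\big(-e^{\alpha_j-s}-e^{s-\beta}\big).
\end{equation*}
We call $(c,\beta)$ \emph{good} if (a) and (c) of Lemma \ref{good} hold and $|\beta-L|\le L/10$. This is the case w.h.p. Since $|\alpha_j|\le E_j$, for good $(c,\beta)$ and fast $j$ we have, uniformly,
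\begin{equation}\label{flat}
C^{-1}\le N\sup f_j\le C,\qquad f_j=(1+o(1))\sup f_j\quad\text{on }[L/4,3L/4].
\end{equation}

The next lemma says that the observer does not notice moderate changes of the fast phases. Let $\sigma_j=\log^2N$ if $j$ is fast, and $\sigma_j=0$ otherwise.

\begin{lemma}\label{insens}
For good $(c,\beta)$ and all $t,x\in\R$,
\begin{equation*}
\E\big[\cN(t,Y+x;s+\sigma)-\cN(t,Y+x;s-\sigma)\ \big|\ c,\beta\big]\le CN^{-1/20}\log^3N .
\end{equation*}
\end{lemma}

\textbf{Proof.} Fix a fast $j$ and arbitrary values of the other phases. Let $\phi(s_j)$ be the average of $\cN(t,Y+x;s)$ over $Y$. It is nondecreasing. By Lemma \ref{good} (a), all components of $\Delta_j$ are bounded above by $\Delta=C\log N$. By \eqref{rem0} and monotonicity,
\begin{equation*}
\phi(+\infty)-\phi(-\infty)\le1+\frac3L\int_\R\big(\cN^{(j)}(t,y-\Delta;s)-\cN^{(j)}(t,y;s)\big)dy\le1+\frac{3N\Delta}L\le C\log N .
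\end{equation*}
Hence the expectation of $\phi(s_j+\sigma_j)-\phi(s_j-\sigma_j)$ is at most $2\sigma_j\sup f_j\cdot C\log N\le CN^{-1}\log^3N$. We change the fast phases one at a time and use their independence.\fin

\section{Mixing}\label{S7}

\subsection{Exchanging two fast quasi-particles}

\begin{lemma}\label{key}
Consider a sequence of $n$-tuples $(\zeta_1,\dots,\zeta_n)$ in $\R^2$ with $\zeta_1=0$ and $\max_l|\zeta_l|\to\infty$. There are a subsequence, a nonempty proper subset $\cG\subset\{1,\dots,n\}$ and a number $r>0$ with the following property. For all $\varphi_1,\dots,\varphi_n$, the functions
\begin{equation*}
F=\prod_{l\notin\cG}F_{\varphi_l}\circ\Theta_{\zeta_l},\qquad G=\prod_{l\in\cG}F_{\varphi_l}\circ\Theta_{\zeta_l}
\end{equation*}
satisfy $\int FG\,d\mu-\int F\,(G\circ\tau_{-r})\,d\mu\to0$ along the subsequence.
\end{lemma}

\textbf{Proof.} We split the proof into five steps.

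\textit{Step 1. The scales.} Write $\zeta_l=(t_l,y_l)$. Let $D\ge e$ be the least number with $|y_l|\le D$ and $|t_l|\le D/\log D$ for all $l$. Then $D\to\infty$. We choose
\begin{equation*}
N=\lfloor D\sqrt{\log D}\rfloor,\qquad\text{so that}\quad D=o(N),\quad N/\log N=o(D).
\end{equation*}
By the first relation, Lemma \ref{approx} applies to every $\zeta_l$. So it suffices to show that $\E H-\E H'\to0$, where
\begin{equation*}
H=(FG)(\tau_Y\omega_N),\qquad H'=(F\cdot G\circ\tau_{-r})(\tau_Y\omega_N).
\end{equation*}
By the second relation, $E_i=o(D)$ for all fast $i$ when $(c,\beta)$ is good.

\textit{Step 2. Two windows for the phases.} Along a subsequence, $t_l\log N/(\gamma D)\to\hat t_l$ and $y_l/D\to\hat y_l$. The point $(\hat t_l,\hat y_l)$ is zero for $l=1$, and is nonzero for some $l$ by the choice of $D$. So we can fix $\theta\in(\frac14,\frac12)$ for which the numbers $\hat y_l-\theta\hat t_l$ are not all equal. Let $d_0$ be the smallest of them, $d_0+4d$ the next larger value, and $\cG$ the set of indices at which $d_0$ is attained. Fix $\theta'\in(\theta,\frac12)$ with $(\theta'-\theta)\max_l|\hat t_l|\le d/4$, and set
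\begin{equation*}
r=(4-b)\log(\theta'/\theta),\qquad I_\pm=Y+(d_0\pm2d)D+[-dD,dD].
\end{equation*}
Suppose that $|\hat c_i-\theta|\le2(\theta'-\theta)$ and that $(t,x)$ is at bounded distance from $(t_l,Y+y_l)$. Then $x-tc_i-Y$ differs from $(\hat y_l-\theta\hat t_l)D$ by at most $dD/2+o(D)$. For large $N$ it follows that
\begin{equation}\label{sides}
\begin{aligned}
s_i+tc_i-x&\ge dD/3&&\text{if }s_i\in I_+\text{ and }l\in\cG,\\
s_i+tc_i-x&\le-dD/3&&\text{if }s_i\in I_+\text{ and }l\notin\cG,\text{ or if }s_i\in I_- .
\end{aligned}
\end{equation}

\textit{Step 3. An exchange almost preserves the law.} Fix $\eta\in(0,1)$. By Lemma \ref{good}, w.h.p.\ $(c,\beta)$ is good and we can select, as a function of $c$, a family of $M=\lfloor N^{1/4}\rfloor$ disjoint pairs $\pi=(i,i')$ as follows. Both $\hat c_i$ and $\hat c_{i'}$ exceed $1/5$ and lie within $2(\theta'-\theta)$ of $\theta$, and
\begin{equation}\label{ratio}
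|(4-b)\log(c_{i'}/c_i)-r|\le\eta/2 .
\end{equation}
In Steps 3 and 4 we condition on such $(c,\beta)$ and on $Y$, and regard $H,H'$ as functions of $s$. All bounds are uniform in the conditioning.

Consider the events
\begin{equation*}
\mathcal A_\pi=\{s_i\in I_+,\ s_{i'}\in I_-\},\qquad\mathcal B_\pi=\{s_i\in I_-,\ s_{i'}\in I_+\}.
\end{equation*}
The map $s\mapsto s^\pi$ which subtracts $4dD$ from $s_i$ and adds $4dD$ to $s_{i'}$ carries $\mathcal A_\pi$ onto $\mathcal B_\pi$. Since $I_\pm\subset[L/4,3L/4]$, it changes the density by a factor $1+o(1)$, by \eqref{flat}. Moreover $\PP(\mathcal A_\pi)\ge(D/N)^2/C\ge1/(C\log N)$. Put $a_\pi=1/(M\,\PP(\mathcal A_\pi))$. Different pairs are independent, so the sums $\sum_\pi a_\pi1_{\mathcal A_\pi}$ and $\sum_\pi a_\pi1_{\mathcal B_\pi}$ have mean $1+o(1)$ and variance $O(M^{-1}\log N)$. As $|H|=|H'|=1$,
\begin{equation*}
\E H=\E\sum_\pi a_\pi1_{\mathcal B_\pi}H(s)+o(1)=\E\sum_\pi a_\pi1_{\mathcal A_\pi}H(s^\pi)+o(1),
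\end{equation*}
and consequently
\begin{equation}\label{swap}
\E H-\E H'=\E\sum_\pi a_\pi1_{\mathcal A_\pi}\big(H(s^\pi)-H'(s)\big)+o(1).
\end{equation}

\textit{Step 4. The effect of an exchange.} Let $s\in\mathcal A_\pi$, and let $(t,x)$ range over a bounded neighbourhood of $(t_l,Y+y_l)$. By \eqref{sides} and Step 1, Lemma \ref{remove} applies at time $t$ to $i$ and $i'$ with $R=dD/4$. It still applies after bounded changes of $s_i,s_{i'}$ and arbitrary changes of the other phases. Deleting one quasi-particle does not increase the quantity $E$ of the other. We write $f\simeq\tilde f$ if $\tilde f(x+\delta)\le f(x)\le\tilde f(x-\delta)$ with $\delta=O(e^{-dD/4})$.

If $l\notin\cG$, both quasi-particles are on the left of $x$, before and after the exchange. So
\begin{equation*}
\cN(t,\cdot\,;s^\pi)\simeq\cN^{(i,i')}(t,\cdot\,;s)\simeq\cN(t,\cdot\,;s).
\end{equation*}

Let $l\in\cG$. Define $v_j=\Delta_{i'}(j)-\Delta_i(j)$ for $j\ne i,i'$, and $v_i=v_{i'}=r$. We delete first the quasi-particle on the left of $x$, and then the one on the right. The latter is $i'$ for $s^\pi$ and is $i$ for $s+v$. This gives
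\begin{equation*}
\cN(t,\cdot\,;s^\pi)\simeq1+\cN^{(i,i')}(t,\cdot\,;s+\Delta_{i'})=1+\cN^{(i,i')}(t,\cdot\,;s+v+\Delta_i)\simeq\cN(t,\cdot\,;s+v).
\end{equation*}
By \eqref{Delta},
\begin{equation*}
v_j=(4-b)\log(c_{i'}/c_i)+h(c_j/c_{i'})-h(c_j/c_i),\qquad j\ne i,i'.
\end{equation*}
The last two terms are $O(c_j/\log N)$ if $j$ is not fast, and $O(\log N)$ if $j$ is fast. By \eqref{ratio}, for large $N$ we have $|v_j-r|\le\eta/2+\eta c_j+\sigma_j$ for all $j$.

Put $r_l=r$ for $l\in\cG$ and $r_l=0$ otherwise. Adding $\eta c$ to the phases advances time by $\eta$. So monotonicity gives, for every $l$,
\begin{equation*}
\cN(t-\eta,x-r_l+\eta;s-\sigma)\le\cN(t,x;s^\pi)\le\cN(t+\eta,x-r_l-\eta;s+\sigma).
\end{equation*}
The number $\cN(t,x-r_l;s)$ lies between the same bounds. Thus it differs from $\cN(t,x;s^\pi)$ by at most $\mathcal D(t,x-r_l)$, where
\begin{equation*}
\mathcal D(t,x)=\cN(t+\eta,x-\eta;s+\sigma)-\cN(t-\eta,x+\eta;s-\sigma).
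\end{equation*}
Next, observe that
\begin{equation*}
\Gamma_{\varphi_l}(\Theta_{\zeta_l}\tau_Y\omega_N)=\iint\partial_x\varphi_l(t,x)\,\cN(t_l+t,Y+y_l+x;s)\,dt\,dx .
\end{equation*}
Hence on $\mathcal A_\pi$, with a rectangle $Q$ and a constant $C$ depending only on $r$ and the $\varphi_l$,
\begin{equation*}
|H(s^\pi)-H'(s)|\le\mathcal E:=\sum_{l=1}^n\min\Big\{2,\ C\iint_Q\mathcal D(t_l+t,Y+y_l+x)\,dt\,dx\Big\}.
\end{equation*}
The variable $\mathcal E$ is bounded and does not depend on $\pi$. We insert this in \eqref{swap} and remove the conditioning, to obtain
\begin{equation}\label{almost}
|\E H-\E H'|\le\E\,\mathcal E+o(1).
\end{equation}

\textit{Step 5. The error term.} By Lemma \ref{insens}, replacing $\sigma$ by $0$ in $\mathcal D$ changes $\E\,\mathcal E$ by $o(1)$. After this replacement, the integral in $\mathcal E$ is the difference of the integrals of $\cN(t_l+\cdot,Y+y_l+\cdot\,;s)$ over the two rectangles $Q\pm(\eta,-\eta)$. It is at most $C\eta$ times the oscillation of this function on a fixed larger rectangle. The oscillation is at most the number of world lines of $\Theta_{\zeta_l}\tau_Y\omega_N$ meeting that rectangle. By Lemma \ref{approx} and the invariance of $\mu$,
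\begin{equation*}
\limsup\E\,\mathcal E\le n\int\min\{2,C\eta\,\xi\}\,d\mu,
\end{equation*}
where $\xi$ counts the world lines meeting a fixed bounded set. It is finite by Lemma \ref{exist}. We let $\eta\to0$ and use \eqref{almost}.\fin

\subsection{Conclusion of the proof}

\textbf{Proof of Theorem \ref{main} (iii).} We use induction on $n$, the case $n=1$ being the invariance of $\mu$. By density and H\"older's inequality it suffices to take $F_l=F_{\varphi_l}$, and by invariance we may assume $\zeta_1=0$. It is enough to prove \eqref{mix} along a subsequence of any given sequence of tuples.

Take the subsequence, $\cG$, $r$, $F$ and $G$ from Lemma \ref{key}. The lemma also applies to translates of the $\varphi_l$. So for each fixed $M$,
\begin{equation*}
\int FG\,d\mu-\int F\,G_M\,d\mu\to0,\qquad G_M=\frac1M\sum_{k=0}^{M-1}G\circ\tau_{-kr}.
\end{equation*}
Both $\cG$ and its complement have fewer than $n$ elements. By the induction hypothesis,
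\begin{equation*}
\int F\,d\mu\to\prod_{l\notin\cG}\int F_l\,d\mu,\qquad\int G_M\,d\mu\to g_*:=\prod_{l\in\cG}\int F_l\,d\mu,
\end{equation*}
and
\begin{equation*}
\int|G_M-g_*|^2d\mu\to\frac1{M^2}\sum_{k,k'=0}^{M-1}\prod_{l\in\cG}\int(F_l\circ\tau_{(k'-k)r})\,\overline{F_l}\,d\mu-|g_*|^2 .
\end{equation*}
The measure $\mu$ is mixing under translations (Lemma \ref{renewal}), so the right side tends to zero as $M\to\infty$. Since $|F|=1$, we conclude that $\int FG\,d\mu-g_*\int F\,d\mu\to0$. This is \eqref{mix}.\fin

\appendix
\section{Appendix}

\subsection{Spectral coordinates}

The following result is due to \cite{BSS} for $b=2$ and to \cite[Section 2, in particular Theorems 2.10, 2.12 and Corollary 2.23]{LS} for $b=3$. Both cases are presented in the survey \cite{LS2}.

\begin{theorem}\label{spec}
There is a smooth bijection $(c,s)\mapsto(x,m)$ from $\{0<c_1<\dots<c_N\}\times\R^N$ onto $\{x_1<\dots<x_N,\ m_k>0\}$ with the following properties.
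\begin{enumerate}
\item The positions are given by \eqref{X}, and \eqref{ode} becomes $\dot c=0$, $\dot s=c$.
\item The elementary symmetric functions of the speeds are
\begin{equation}\label{esym}
\mathsf e_n(c)=\sum_{k_1<\dots<k_n}m_{k_1}\cdots m_{k_n}\prod_{l=1}^{n-1}\big(1-e^{x_{k_l}-x_{k_{l+1}}}\big)^{b-1}.
\end{equation}
\item For $b=2$, the $\lambda_j=1/c_j$ are the values of $z$ for which $\frac14\psi-\psi''=z\psi\sum_km_k\delta_{x_k}$ has a nonzero bounded solution.
\item For $b=3$, let $\psi$ solve
\begin{equation}\label{cubic}
\psi'-\psi'''=2z\psi\sum_km_k\delta_{x_k},
\end{equation}
with $\psi=e^x$ for $x<x_1$ and $\psi=\mathsf A(z)e^x+\mathsf B(z)+\mathsf C(z)e^{-x}$ for $x>x_N$. Then
\begin{equation}\label{weyl}
-\frac{\mathsf B(z)}{2z\mathsf A(z)}=\sum_j\frac{e^{s_j}}{z-\lambda_j},
\end{equation}
and $\mathsf A(z)=\prod_j(1-z/\lambda_j)$.
\end{enumerate}
\end{theorem}

Writing the two spectral problems as integral equations, we see that the $c_j$ are the eigenvalues of the matrix
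\begin{equation}\label{K}
K_{kl}=g(x_k-x_l)\,m_l,\qquad g(r)=\begin{cases}e^r,&r\le0,\\1+(b-2)(1-e^{-r}),&r\ge0.\end{cases}
\end{equation}
Indeed, $g'-g'''=2\delta_0$ for $b=3$. For $b=2$ the Green function is $e^{-|r|/2}=e^{-r/2}g(r)$, which gives a matrix similar to $K$.

\subsection{Renewal processes}

We use the coupling theorem for renewal processes, see \cite[Chapter VII, Sections 1 and 2]{As}.

\begin{lemma}\label{renewal}
Suppose that the gap distribution has a density and a finite mean. A renewal process with any distribution of its first point can be coupled with the stationary one, so that they coincide to the right of an a.s.\ finite point. Consequently the stationary process is mixing under translations. Both statements remain true when independent i.i.d.\ marks are attached to the points.
\end{lemma}

\end{document}
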